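# On uniqueness sets formed with the zeros of an L-function, and on summation formulas over the primes

Claude

*Autonomous unpublished manuscript*

For every L-function we determine the density of nodes at which a function is recovered from its values at the nodes and from its Mellin transform at the non-trivial zeros. Nothing is assumed about the position or the multiplicities of the zeros. From degree five on, the primes and their inverses suffice as nodes.

## Summary

Let $L(s)=\sum a_nn^{-s}$, with $a_1=1$, converge absolutely in some half-plane. We assume that, for some polynomial $P\ne0$, some $Q>0$ and a non-empty finite family of $\alpha_j>0$, $\mu_j\in\mathbb C$, the function
$$\xi(s)=P(s)\,Q^s\prod_j\Gamma(\alpha_js+\mu_j)\,L(s)$$
is entire of finite order, with $\xi(s)=\omega\,\overline{\xi(1-\bar s)}$ and $|\omega|=1$. This covers the Riemann, Dirichlet and Dedekind functions, the standard L-functions of unitary cusp forms on $GL(n)$, and the non-constant functions of the Selberg class. The degree, the conductor and the *critical density* are
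$$d=2\sum\alpha_j,\qquad q=(2\pi)^dQ^2\prod\alpha_j^{2\alpha_j},\qquad D_0=d\,q^{-1/d}.$$

Let $K=L^2((0,\infty),dx)$ and $\widehat f(s)=\int_0^\infty f(x)x^{s-1}dx$. We use three subspaces of $K$:

- $K^\infty$ consists of the $f$ with $(x\frac d{dx})^jf\in K$ for all $j$.
- $\mathcal S$ consists of the $f$ for which $\widehat f$ is entire and rapidly decreasing in each vertical strip.
- $\mathcal A$ consists of the $f$ with $\widehat f(\frac12+i\tau)\ll e^{-\varepsilon|\tau|}$ for some $\varepsilon>0$.

We say that $\widehat f$ *vanishes at the zeros* if $\widehat f/\xi$ is entire. The multiplicity of a zero $\rho$ of $\xi$ is written $m_\rho$.

To a set of nodes $X\subset(0,\infty)$ we attach
$$Y_+=\{x^{2/d}:x\in X,\ x\ge1\},\qquad Y_-=\{x^{-2/d}:x\in X,\ x<1\}.$$
A set $Y\subset[1,\infty)$ is *separated* if its gaps are bounded below. Its lower density is
$$\underline D(Y)=\lim_{r\to\infty}\ \liminf_{y\to\infty}\ \frac{\#(Y\cap[y,y+r))}{r},$$
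and its upper density $\overline D(Y)$ is defined in the same way with $\limsup$. We call $X$:

- *supercritical* if it has a subset for which $Y_\pm$ are separated and $\underline D(Y_+)\underline D(Y_-)>D_0^2$;
- *subcritical* if $Y_\pm$ are separated and $\overline D(Y_+)\overline D(Y_-)<D_0^2$.

**Theorem 1.** *(i) Let $X$ be supercritical and let $f\in K^\infty$ vanish on $X$. Then $\widehat f$ is entire, and if it vanishes at the zeros then $f=0$.*

*(ii) Let $X$ be subcritical. The functions $f\in\mathcal S\cap\mathcal A$ which vanish on $X$, and whose Mellin transforms vanish at the zeros, form a space of infinite dimension.*

For the Riemann zeta function the threshold is at the nodes $n^{\pm1/2}$.

Call a family $(\beta_x)_{x\in X}$ *tempered* if $\sum|\beta_x|\max(x,1/x)^{-A}<\infty$ for some $A$. There are heights $T_n\to\infty$, depending only on $L$, for which the next theorem holds. A *summation formula on $X$* is a tempered family such that, for suitable numbers $v_{\rho,j}$ and all $f\in\mathcal S$,
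$$\sum_{x\in X}\beta_xf(x)=\lim_{n\to\infty}\sum_{|\operatorname{Im}\rho|<T_n}\ \sum_{j<m_\rho}v_{\rho,j}\widehat f^{(j)}(\rho).$$

**Theorem 2.** *Let $X$ be supercritical and $x_0>0$. There are a tempered family $(u_x)$ and numbers $v_{\rho,j}$ such that, for all $f\in\mathcal S$,*
$$f(x_0)=\sum_{x\in X}u_xf(x)+\lim_{n\to\infty}\sum_{|\operatorname{Im}\rho|<T_n}\ \sum_{j<m_\rho}v_{\rho,j}\widehat f^{(j)}(\rho).$$
*The space of summation formulas on $X$ has infinite dimension if $X$ is supercritical, and finite dimension if $X$ is subcritical.*

Decay of $f$ lowers the threshold along a circle. We say that $Y$ has *minimal density at least $D$* if, for every $\eta>0$, it has at least $(D-o(1))\eta r$ points in $[r,(1+\eta)r]$ as $r\to\infty$.

**Theorem 3.** *Let $a>0$ and $D\ge0$. Consider the continuous functions $f$ which vanish on $X$, whose Mellin transforms vanish at the zeros, and which satisfy*
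$$x^{1/2}f(x)\ll\exp\big(-\pi a(x^{2/d}+x^{-2/d})\big).$$

*(i) If $Y_\pm$ have minimal density at least $D$ and $a^2+D^2>D_0^2$, then $f=0$.*

*(ii) If $Y_\pm$ are separated, $\overline D(Y_\pm)\le D$ and $a^2+D^2<D_0^2$, these functions form a space of infinite dimension.*

**Theorem 4.** *Let $X$ consist of the primes and their inverses.*

*(i) A function of $\mathcal A$ which vanishes on $X$ has an entire Mellin transform if $d>2$. The set $X$ and the zeros form a uniqueness pair for $\mathcal A$ if and only if $d>2$.*

*(ii) If $d>80/19$, in particular if $d\geq5$, then $X$ is supercritical. Thus $L$ has infinitely many linearly independent summation formulas relating the primes to its zeros.*

*(iii) If $d\le2$, then $X$ is subcritical, and these formulas span a space of finite dimension.*

---

In [4] Burnol attached to the zeros of $\zeta$ the vectors $Z^\Lambda_{\rho,k}$ of a Sonine space. They are perpendicular to a subspace $W_\Lambda$ generated by functions with Mellin transforms $\zeta(s)\widehat\phi(s)$. In [5] he determined when they span the Sonine space. In those papers the functions vanish on an interval. Here they vanish only on a discrete set.

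The closest earlier result is the interpolation formula of Bondarenko, Radchenko and Seip [3], which builds on [12] and uses the zeros of $\zeta$ with the nodes $n^{\pm1/2}$. Their method rests on modular forms and on the stability of the nodes under multiplication by integers. It also covers Dirichlet L-functions and some L-functions of degree two. Kulikov [7] proved a necessary density condition for such formulas.

For the ordinary Fourier transform, Kulikov, Nazarov and Sodin [8], following Ramos and Sousa [13], found the sharp threshold for two real sequences subject to gap conditions. Lysen [10] obtained the corresponding result in Hardy's class. These theorems do not apply to the zeros of an L-function, which are not known to be real after rotation, nor to satisfy such gap conditions.

We take from [8] the plan of combining an inequality of Poincaré type with the theory of entire functions, and from [3] the contour integration in Section 5. Our main tool is Lemma 2.1, a convexity inequality which crosses the critical strip without loss and so replaces all information about the zeros.

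We use the following theorem of Beurling and Kahane ([2], [6]; see [11]). Let $Z\subset\mathbb R$ be separated, and let $PW_b$ be the space of $L^2$ functions with spectrum in $[-b,b]$ (for the exponentials $e^{i\tau y}$).

- If the lower uniform density of $Z$ exceeds $b/\pi$, then $\|v\|^2\ll\sum_Z|v(y)|^2$ on $PW_b$.
- If its upper uniform density is less than $b/\pi$, then restriction maps $PW_b$ onto $\ell^2(Z)$.

## 1. The functions $\Xi$ and $\Theta$

We change variables so that the degree becomes two:
$$y=x^{2/d},\qquad z=\sigma+i\tau=\tfrac d2\big(s-\tfrac12\big),\qquad G(y)=x^{1/2}f(x).$$
Then $\widehat G(z)=\frac2d\widehat f(s)$. We write $\mathcal Y=Y_+\cup Y_-^{-1}$ for the new nodes, and keep the letter $\mathcal S$ for the corresponding class of functions $G$.

Put $c=\pi D_0$. By Stirling's formula, and since $L(s)=1+O(2^{-\operatorname{Re}s})$, a constant multiple $\Xi(z)$ of $\xi(s)$ satisfies
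$$\Xi(z)=\gamma(z)R(z),\qquad\gamma(z)=c^{-z}\Gamma(z+\nu),\qquad R(z)=1+O(1/\sigma)\quad(\sigma\ge\sigma_0)\tag{1.1}$$
for some $\nu\in\mathbb C$. We take $\sigma_0\ge1+|\nu|$ so large that $\frac12\le|R|\le2$ for $\sigma\ge\sigma_0$. With a new constant $\omega$ of modulus one,
$$\Xi(z)=\omega\,\overline{\Xi(-\bar z)}.\tag{1.2}$$
The Phragmén–Lindelöf principle, applied to $\Xi(z)e^{\mp i\pi z/2}z^{-C}$ in half-strips, gives in each vertical strip
$$\Xi(z)\ll(1+|\tau|)^Ce^{-\pi|\tau|/2}.\tag{1.3}$$

Two operations preserve the property that $\widehat G/\Xi$ is entire.

- The involution $G^*(y)=\overline{G(1/y)}$ has Mellin transform $\overline{\widehat G(-\bar z)}$. It exchanges the roles of $Y_+$ and $Y_-$.
- The dilation $G(y)\mapsto G(ry)$ multiplies the densities of $Y_+$ by $r$ and those of $Y_-$ by $1/r$.

We may therefore assume that $Y_\pm$ are separated, with $\underline D(Y_\pm)>c/\pi$ in the supercritical case and $\overline D(Y_\pm)<c/\pi$ in the subcritical case.

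**Lemma 1.1.** *For all large $n$ there is $t_n\in[n,n+1]$ such that*
$$|\Xi(\sigma\pm it_n)|\ge t_n^{-C}e^{-\pi t_n/2}\qquad(|\sigma|\le\sigma_0).$$

*Proof.* We use Cartan's minimum modulus theorem ([9], Lecture 11). If $F(0)=1$ and $|F|\le M$ in the disc of radius $2er$, then $\log|F|\ge-C_\eta\log M$ in the disc of radius $r$, outside discs whose radii sum to at most $\eta r$.

Apply it to the two functions $\Xi(\sigma_0\pm in+z)/\Xi(\sigma_0\pm in)$, with $r=2\sigma_0+1$. By (1.1) and (1.3) we may take $M=n^C$. For a fixed small $\eta$, some pair of horizontal segments at heights $\pm t_n$ avoids all the exceptional discs. $\bullet$

The heights of the Summary are $T_n=2t_n/d$. The maximum principle on the rectangles between consecutive $t_n$ gives the following consequence. Suppose that $\Psi=\widehat G/\Xi$ is entire and that $\widehat G\ll(1+|\tau|)^{-N}$ in a strip $|\sigma|\le A$, with $A\ge\sigma_0$. Then in that strip
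$$\Psi(z)\ll(1+|\tau|)^{C_A-N}e^{\pi|\tau|/2}.\tag{1.4}$$

For $|\arg y|<\pi/2$ let
$$\Theta(y)=\frac1{2\pi i}\int_{(\sigma)}\Xi(z)y^{-z}dz .$$
For $|\operatorname{Im}w|<\pi/2$, the function $y\mapsto\Theta(ye^{-w})$ belongs to $\mathcal S$ and has Mellin transform $e^{wz}\Xi(z)$. By (1.2), $\Theta(1/y)=\omega\,\overline{\Theta(\bar y)}$.

**Lemma 1.2.** *As $|y|\to\infty$ with $|\arg y|\le\frac\pi2-\delta$, one has*
$$\Theta(y)=(cy)^\nu e^{-cy}\big(1+O(1/|y|)\big).$$

*Proof.* Let $u=cy$ and $r=\operatorname{Re}u$. By (1.1),
$$\Theta(y)-u^\nu e^{-u}=\frac{u^\nu}{2\pi i}\int_{(r)}\Gamma(w)u^{-w}\big(R(w-\nu)-1\big)\,dw .$$
For $w=r+i\tau$ put $g(\tau)=\operatorname{Re}(w\log w-w-w\log u)$. Then $|\Gamma(w)u^{-w}|\ll r^{-1/2}e^{g(\tau)}$.

We have $g'=\arg u-\arg w$ and $g''=-r/(r^2+\tau^2)$. So $g$ is concave, with maximum $-r$ at $w=u$. Moreover $g''\ll_\delta-1/r$ for $|\tau-\operatorname{Im}u|\le r$, in the sense that $-g''\gg_\delta1/r$ there. By concavity $\int e^gd\tau\ll r^{1/2}e^{-r}$. Since $R-1\ll1/r$ on the line, the lemma follows. $\bullet$

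## 2. The space $\mathcal M$ and the norms $N(A)$

Let $\mathcal M$ be the space of $G\in\mathcal S$ for which $\Psi=\widehat G/\Xi$ is entire. Put
$$N_\sigma^2=\int_0^\infty|G(y)|^2y^{2\sigma}\frac{dy}y=\frac1{2\pi}\int|\widehat G(\sigma+i\tau)|^2d\tau,\qquad N(A)^2=N_A^2+N_{-A}^2 .$$
The norm $N(A)$ increases with $A\ge0$ and is the same for $G$ and $G^*$. For an integer $k\ge1$ put
$$I_k(A)^2=\frac1{2\pi}\int(|\tau|+k)^{2k}\,|\widehat G(A-k+i\tau)|^2d\tau .$$

In this section $C$ denotes constants independent of $k$, $A$ and $G$. The constants $C_k$ may also depend on $k$.

**Lemma 2.1.** *For $G\in\mathcal M$ and $A\ge A_0(k)$,*
$$I_k(A)\le Cc^kN(A)+C_kA^kN(A-k).\tag{2.1}$$

*Proof.* Let $m(\tau)=\log|\gamma(A+i\tau)|$. Since $(\log\Gamma)''(w)=1/w+O(|w|^{-2})$ for $\operatorname{Re}w\geq1$, we have for large $A$
$$|m''(\tau)|\le\frac{2A}{A^2+\tau^2}\le h(\tau):=\frac{18A}{9A^2+\tau^2}.$$
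Direct differentiation gives $h''\le\frac2{3A^2}h$. Define
$$\Phi(\sigma,\tau)=m(\tau)-(A^2-\sigma^2)h(\tau).$$
For $|\sigma|\le A$ its Laplacian is
$$m''+2h-(A^2-\sigma^2)h''\ge-h+2h-\tfrac23h>0 .$$
Hence $U=|\Psi|^2e^{2\Phi}$ is subharmonic in this strip.

By (1.4) and Cauchy's estimates, $U$ and its first two derivatives decrease rapidly in $\tau$. So $J(\sigma)=\int U\,d\tau$ satisfies $J''=\int(U_{\sigma\sigma}+U_{\tau\tau})\,d\tau\ge0$.

On both edges $\sigma=\pm A$ we have $e^\Phi=|\gamma(A+i\tau)|\le2|\Xi|$, by (1.1) and (1.2). By convexity,
$$J(\sigma)\le8\pi N(A)^2\qquad(|\sigma|\le A).$$

Now take $\sigma=A-k\ge\sigma_0$ and $|\tau|\ge6\sqrt k\,A$. Then $(A^2-\sigma^2)h\le36kA^2/\tau^2\le1$, so $e^m\le e\cdot e^\Phi$. Also
$$|\Xi(A-k+i\tau)|\le\frac{2c^ke^{m(\tau)}}{\prod_{j=1}^k|A-j+\nu+i\tau|}.$$
For $A\ge A_0(k)$ the denominator is at least $\frac12(|\tau|+k)^k$. Hence on this range
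$$(|\tau|+k)^k|\widehat G|\le4e\,c^k\,U^{1/2},$$
which gives the first term of (2.1). The range $|\tau|\le6\sqrt k\,A$ gives the second. $\bullet$

For the rest of this section $X$ is supercritical. Fix $b$ with $c<b<\pi\underline D(Y_\pm)$, and put
$$S(A)^2=\sum_{y\in\mathcal Y}\max(y,1/y)^{2A}|G(y)|^2 .$$

**Lemma 2.2.** *For $G\in\mathcal S$ and $A\ge k$,*
$$N_A\le Cb^{-k}I_k(A)+CS(A)+C_kN(A-k).\tag{2.2}$$

*Proof.* Choose $y_1$ large, and complete $Y_+\cap[y_1,\infty)$ by a fine arithmetic progression in $(-\infty,y_1-1]$. This gives a separated set $Z\subset\mathbb R$ of lower uniform density greater than $b/\pi$.

Let $u$ belong to the Sobolev space $H^k(\mathbb R)$. Write $u=u_1+u_2$, with $u_1\in PW_b$ and $u_2\perp PW_b$. Then
$$\|u_2\|+\|u_2'\|\le(1+b)b^{-k}\|u^{(k)}\|.$$
Since $Z$ is separated, $\sum_Z|u_2|^2\le C(\|u_2\|+\|u_2'\|)^2$. The Beurling–Kahane theorem, applied to $u_1=u-u_2$, gives
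$$\|u\|\le Cb^{-k}\|u^{(k)}\|+C\Big(\sum_Z|u|^2\Big)^{1/2}.$$

We apply this to $u=\chi v$, where $v=y^{A-1/2}G$ and $0\le\chi\le1$ is a fixed smooth function, equal to $0$ for $y\le y_1$ and to $1$ for $y\ge y_1+1$. In $L^2((0,\infty),dy)$ we have
$$\|v\|=N_A,\qquad\|v\|_{L^2(0,y_1+1)}\le C_kN_{A-k},\qquad\|v^{(k)}\|\le I_k(A).$$
The last bound holds because the Mellin transform of $v^{(k)}$ at $\frac12+i\tau$ is
$$\pm\prod_{j=1}^k\big(\tfrac12-j+i\tau\big)\,\widehat G(A-k+i\tau).$$
Leibniz's rule and the interpolation inequality for intermediate derivatives on $[y_1,y_1+1]$ give
$$\|u^{(k)}\|\le2\|v^{(k)}\|+C_k\|v\|_{L^2(y_1,y_1+1)}.$$
Finally $\sum_Z|u|^2\le S(A)^2$. These estimates prove (2.2). $\bullet$

Insert (2.1) in (2.2), do the same for $G^*$, and add. The coefficient of $N(A)$ on the right is $C(c/b)^k$, with $C$ independent of $k$. We fix $k$ so that this is at most $\frac12$, and obtain:

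**Proposition 2.3.** *There are $k$, $A_0$ and $C$ such that, for all $G\in\mathcal M$ and $A\ge A_0$,*
$$N(A)\le CS(A)+CA^kN(A-k).\tag{2.3}$$

## 3. The diagram $\Delta$

We say that a continuous function $G$ *decays exponentially* if, for some $C$ and all real $\sigma$,
$$\int_0^\infty|G(y)|\,y^{\sigma}\frac{dy}y\ll C^{|\sigma|}\,\Gamma(|\sigma|+1).$$
This holds if $G\ll e^{-\varepsilon(y+1/y)}$. By Cauchy–Schwarz it also holds if $N(A)\le(CA)^A$ for all large $A$.

For $a>0$ let
$$\Omega_a=\{w:\ |\operatorname{Im}w|<\pi/2,\ \operatorname{Re}(ce^{-w})\ge a\}.$$

**Lemma 3.1.** *Let $G\neq0$ decay exponentially, and let $\Psi=\widehat G/\Xi$ be entire. Then $\Psi$ has exponential type. If $\widehat G(z)\ll a^{-\sigma}\Gamma(\sigma+1)$ for $\sigma\ge1$, the conjugate indicator diagram $\Delta$ of $\Psi$ is contained in $\Omega_a$.*

*Proof.* The bound $\Psi\ll e^{C|z|}$ follows from (1.1), (1.2) and Stirling's formula for $|\sigma|\ge\sigma_0$, and from (1.4) for $|\sigma|\le\sigma_0$.

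The diagram $\Delta$ is the non-empty compact convex set such that ([9], Lecture 9)
$$\limsup_{r\to\infty}\frac{\log|\Psi(re^{i\theta})|}r=\max_{w\in\Delta}\operatorname{Re}(we^{i\theta}).$$
For $|\theta|<\pi/2$, Stirling's formula bounds the left side by
$$\cos\theta\,\log\frac{c\cos\theta}a+\theta\sin\theta .$$
Thus every $w=u+iv\in\Delta$ satisfies
$$u\le\log\frac{c\cos\theta}a+(\theta+v)\tan\theta\qquad(|\theta|<\pi/2).$$
Letting $\theta\to\mp\pi/2$ excludes $\pm v\ge\pi/2$. The choice $\theta=-v$ then gives $ce^{-u}\cos v\ge a$. $\bullet$

**Lemma 3.2.** *Let $F$ be holomorphic in a sector around the positive axis. Suppose that $\log|F(y)|\le b|\operatorname{Im}y|+o(|y|)$ there as $|y|\to\infty$, and that $F$ vanishes on a set of minimal density at least $D>b/\pi$. Then $F(r)\ll e^{-\delta r}$ as $r\to+\infty$, for some $\delta>0$.*

*Proof.* Apply Jensen's formula in the disc of centre $r$ and radius $\eta r$, with $\eta$ small and fixed. The mean of $\log|F|$ on the circle is at most $\frac2\pi b\eta r+o(r)$.

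Let $n(\theta)$ be the number of zeros within distance $\theta r$ of $r$. For each fixed $\theta\le\eta$ we have $n(\theta)\ge(2D\theta-o(1))r$. By Fatou's lemma,
$$\int_0^\eta n(\theta)\frac{d\theta}\theta\ge(2D\eta-o(1))r .$$
Hence $\log|F(r)|\le-2\eta(D-b/\pi)r+o(r)$. $\bullet$

**Proposition 3.3.** *Let $G\ne0$ decay exponentially and vanish on $\mathcal Y$, and let $\widehat G/\Xi$ be entire. Suppose that $Y_\pm$ have minimal density at least $D\geq0$. Then there is $a>0$ with*
$$a^2+\pi^2D^2\le c^2 .$$
*If $G\ll e^{-a_0(y+1/y)}$, one can take $a\ge a_0$.*

*Proof.* The diagram attached to $G^*$ is $-\overline\Delta$. By Lemma 3.1, applied to $G$ and to $G^*$, the set $\Delta$ lies in the strip $|\operatorname{Im}w|<\pi/2$, and
$$a:=\min_{w\in\Delta}\ \min\big(\operatorname{Re}(ce^{-w}),\ \operatorname{Re}(ce^{w})\big)>0 .$$
Under the last hypothesis of the proposition, $a\ge a_0$. Replacing $G$ by $G^*$ if necessary, we assume that the minimum is attained by $\operatorname{Re}(ce^{-w})$.

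Every point $\lambda$ of the compact set $\Sigma=ce^{-\Delta}$ satisfies $\operatorname{Re}\lambda\ge a$ and $\operatorname{Re}(c^2/\lambda)\ge a$. So the points of $\Sigma$ with $\operatorname{Re}\lambda=a$, of which there is at least one, satisfy $|\lambda|\le c$. In particular $a\le c$, and at these points $|\operatorname{Im}\lambda|\le\sqrt{c^2-a^2}$.

Suppose that $\pi D>\sqrt{c^2-a^2}$, and choose $b$ strictly between these two numbers. On the compact subset of $\Sigma$ where $|\operatorname{Im}\lambda|\ge b$, the real part of $\lambda$ is strictly greater than $a$. Therefore, for $y$ in a narrow sector and all $\lambda\in\Sigma$,
$$\operatorname{Re}(\lambda y)\ge a\operatorname{Re}y-b|\operatorname{Im}y| .\tag{3.1}$$

Let $B$ be the Borel transform of $\Psi$. Then $\Psi(z)=\frac1{2\pi i}\oint B(w)e^{wz}dw$ along any contour around $\Delta$. Comparing Mellin transforms, we find for contours close to $\Delta$
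$$G(y)=\frac1{2\pi i}\oint B(w)\,\Theta(ye^{-w})\,dw .$$
So $G$ is holomorphic in a sector. Letting the contour approach $\Delta$, Lemma 1.2 and (3.1) give
$$\log|e^{ay}G(y)|\le b|\operatorname{Im}y|+o(|y|).$$

Lemma 3.2 now yields $G(r)\ll e^{-(a+\delta)r}$ as $r\to+\infty$. By Lemma 3.1, $\Delta\subset\Omega_{a+\delta}$. This contradicts the definition of $a$. $\bullet$

Taking $a_0$ equal to $\pi$ times the parameter $a$ of Theorem 3, this proves Theorem 3(i).

**Corollary 3.4.** *Let $X$ be supercritical. Let $G$ be continuous and vanish on $\mathcal Y$, with all $N(A)$ finite and $\widehat G/\Xi$ entire. If $N(A)\le CA^kN(A-k)$ for all large $A$, then $G=0$.*

*Proof.* Iteration gives $N(A)\le(C'A)^A$ for large $A$, so $G$ decays exponentially. The sets $Y_\pm$ have minimal density at least some $D>c/\pi$. Apply Proposition 3.3. $\bullet$

*Proof of Theorem 1(i).* For $f\in K^\infty$ all the functions $(y\frac d{dy})^jG$ are bounded. Hence $G^{(j)}(y)\ll_jy^{-j}$.

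The gaps of $Y_+$ are bounded. Apply Rolle's theorem repeatedly to the real and imaginary parts of $G$, at $j$ consecutive nodes near $y$. This gives $G(y)\ll_jy^{-j}$ as $y\to\infty$, for every $j$.

The Landau–Kolmogorov inequalities in the variable $\log y$ extend this decay to all $(y\frac d{dy})^iG$. The same argument applies to $G^*$. Thus $G\in\mathcal S$, and $\widehat f$ is entire.

If $\widehat f$ vanishes at the zeros, then $G\in\mathcal M$ and $S(A)=0$. Proposition 2.3 and Corollary 3.4 give $G=0$. $\bullet$

## 4. The functions $G_\phi$

The generators of the space $W_\Lambda$ of [4] are obtained by averaging real dilations over an interval. Here we average complex dilations of $\Theta$ over two arcs, which are exchanged by the functional equation.

Let $Y_\pm$ be separated, and let $a,b>0$ satisfy
$$b>\pi\overline D(Y_\pm),\qquad a^2+b^2<c^2 .$$
For $\phi\in L^2(-b,b)$ put, with $\lambda=a+i\theta$,
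$$G_\phi(y)=\int_{-b}^b\phi(\theta)\,\lambda^{-\nu}\,\Theta(\lambda y/c)\,d\theta .$$
Its Mellin transform is $\Xi(z)\int\phi(\theta)\lambda^{-\nu}(c/\lambda)^zd\theta$. By (1.3) this decreases exponentially in vertical strips. Hence $G_\phi\in\mathcal M$, and the corresponding $f$ lies in $\mathcal S\cap\mathcal A$.

By Lemma 1.2 and the symmetry of $\Theta$, we have for $y\ge1$
$$y^{-\nu}e^{ay}G_\phi(y)=\int_{-b}^b\phi(\theta)e^{-i\theta y}d\theta+O\Big(\frac{\|\phi\|}y\Big),\qquad G_\phi(1/y)\ll\|\phi\|\,y^{\operatorname{Re}\nu}e^{-a'y},\tag{4.1}$$
where $a'=c^2a/(a^2+b^2)>a$.

For $(\phi,\psi)\in L^2(-b,b)^2$ let $G=G_\phi+(G_{\bar\psi})^*$. This depends linearly on the pair. Define
$$T(\phi,\psi)=\Big(\big(y^{-\nu}e^{ay}G(y)\big)_{y\in Y_+},\ \big(y^{-\bar\nu}e^{ay}G(1/y)\big)_{y\in Y_-}\Big).$$

**Proposition 4.1.** *The map $(\phi,\psi)\mapsto G$ is injective. The operator $T$ is bounded into $\ell^2(Y_+)\oplus\ell^2(Y_-)$. Its range has finite codimension and its kernel has infinite dimension.*

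*Proof.* The function $\widehat G/\Xi$ is the Laplace transform of a measure carried by two arcs, $w=\log(c/\lambda)$ and its image under $w\mapsto-\bar w$. The arcs are disjoint because $|\lambda|<c$.

If $G=0$, all the moments of this measure vanish. Its Cauchy transform then vanishes near infinity, hence on the connected complement of the arcs, hence almost everywhere. So the measure is zero, and $\phi=\psi=0$.

By (4.1), $T=T_0+T_1$. Here $T_0$ restricts $\int\phi(\theta)e^{-i\theta y}d\theta$ to $Y_+$ and $\int\psi(\theta)e^{i\theta y}d\theta$ to $Y_-$. The coordinate of $T_1$ at $y$ is a functional of norm $O(1/y)$. Since $Y_\pm$ are separated, $T_1$ is a Hilbert–Schmidt operator.

By the Beurling–Kahane theorem $T_0$ is onto. It remains onto after a sparse progression of negative numbers is adjoined to $Y_+$, so its kernel has infinite dimension.

Let $V$ be a bounded right inverse of $T_0$. Then $TV=1+T_1V$ is a Fredholm operator, so the range of $T$ has finite codimension. If the kernel of $T$ had finite dimension, $T$ would be a Fredholm operator. So would $T_0=T-T_1$, which is false. $\bullet$

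For subcritical $X$ we choose $b<c$ and then $a$ small. The kernel of $T$ gives Theorem 1(ii).

Under the hypotheses of Theorem 3(ii) we can choose $b>\pi D$, and $a$ slightly larger than $\pi$ times the parameter of that theorem. By (4.1) the kernel of $T$ then has the required decay. This proves Theorem 3(ii).

## 5. The summation formulas

**Lemma 5.1.** *Let $(\beta_y)$ be a tempered family such that $\sum\beta_yG(y)=0$ for all $G\in\mathcal M$. Then there is a meromorphic function $H$, with $\Xi H$ entire, such that for all $G\in\mathcal S$*
$$\sum\beta_yG(y)=\lim_{n\to\infty}\ \sum_{|\operatorname{Im}z|<t_n}\operatorname{Res}_z\big(\widehat GH\big).$$

*Proof.* Put
$$H_+(z)=\sum_{y\ge1}\beta_yy^{-z},\qquad H_-(z)=-\sum_{y<1}\beta_yy^{-z}.$$
For some $\sigma_1\ge\sigma_0$ these series converge absolutely and are bounded for $\sigma\ge\sigma_1$ and $\sigma\le-\sigma_1$ respectively. By Mellin inversion,
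$$\sum\beta_yG(y)=\frac1{2\pi i}\int_{(\sigma_1)}\widehat GH_+\,dz-\frac1{2\pi i}\int_{(-\sigma_1)}\widehat GH_-\,dz .\tag{5.1}$$

Take $G(y)=\Theta(ye^{-u})$ with $u$ real. This function lies in $\mathcal M$, so
$$E(u):=\frac1{2\pi i}\int_{(\sigma_1)}\Xi H_+e^{uz}dz=\frac1{2\pi i}\int_{(-\sigma_1)}\Xi H_-e^{uz}dz .$$
Moving the lines outwards shows that $E(u)\ll_Ae^{-A|u|}$ for every $A$. Hence $F(z)=\int E(u)e^{-uz}du$ is entire and bounded in vertical strips.

By Fourier inversion $F=\Xi H_\pm$ on the two lines. By the Phragmén–Lindelöf principle $F$ satisfies (1.3) between them. So $H=F/\Xi$ is polynomially bounded on the segments at heights $\pm t_n$, by Lemma 1.1 and (1.1). The residue theorem applied to (5.1) completes the proof. $\bullet$

Each residue is a linear combination of the values $\widehat f^{(j)}(\rho)$, $j<m_\rho$, with coefficients independent of $f$. So the summation formulas are exactly the tempered families which annihilate $\mathcal M$.

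**Lemma 5.2.** *Let $X$ be supercritical, and let $A_1\ge A_0$, with $A_0$ as in Proposition 2.3. There is $A$ such that $N(A_1)\le A\,S(A)$ for all $G\in\mathcal M$.*

*Proof.* Otherwise there are $G_n\in\mathcal M$ with $N(A_1)=1$ and $S(n)<1/n$. For each fixed $A$ we then have $S(A)\to0$. By induction with (2.3), every norm $N(A)$ is bounded along the sequence.

By (2.1) the $G_n$ are also bounded in $H^1$ on compact subsets of $(0,\infty)$. So a subsequence converges locally uniformly to a continuous function $G$. Since $N(A+1)$ stays bounded, the convergence holds in each norm $N(A)$. In particular the Mellin transforms converge locally uniformly.

The limit $G$ vanishes on $\mathcal Y$, and $\widehat G/\Xi$ is entire. It satisfies $N(A_1)=1$ and $N(A)\le CA^kN(A-k)$ for $A\ge A_0$. This contradicts Corollary 3.4. $\bullet$

*Proof of Theorem 2.* Let $X$ be supercritical and $y_0>0$. Mellin inversion on the line $\sigma=A_1-k$, Cauchy–Schwarz, (2.1) and Lemma 5.2 give, for $G\in\mathcal M$,
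$$|G(y_0)|\ll I_k(A_1)\ll N(A_1)\ll S(A).$$
By the Riesz representation theorem, $G(y_0)=\sum_{y\in\mathcal Y}u_yG(y)$ on $\mathcal M$, where
$$\sum|u_y|^2\max(y,1/y)^{-2A}<\infty .$$
This family is tempered because $Y_\pm$ are separated. Lemma 5.1, applied to the difference of the two sides, gives the interpolation formula.

Now remove any finite set $X_0$ from $X$. The remaining set is still supercritical. The interpolation formulas for the points of $X_0$ are then $\#X_0$ linearly independent summation formulas on $X$. So the space of these formulas has infinite dimension.

Finally let $X$ be subcritical. Multiply the coefficients of a summation formula by $y^{\nu}e^{-ay}$ on $Y_+$ and by $y^{\bar\nu}e^{-ay}$ on $Y_-$. The result is a square-summable sequence which annihilates the range of $T$. By Proposition 4.1 these sequences form a space of finite dimension. $\bullet$

*Proof of Theorem 4.* Here $Y_+=Y_-=\{p^{2/d}\}$.

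If $d\le2$, this set is separated and has upper density $0$. For $d<2$ its gaps tend to infinity, and for $d=2$ one uses the Brun–Titchmarsh inequality. So $X$ is subcritical. With Theorems 1(ii) and 2, this proves (iii) and the necessity of $d>2$ in (i).

If $d>2$, the prime number theorem shows that $Y_\pm$ have minimal density at least $D$ for every $D$. Let $f\in\mathcal A$ vanish on $X$. By Mellin inversion, $G$ is bounded and holomorphic in a sector around the positive axis. Lemma 3.2 with $b=0$, applied to $G$ and to $G^*$, gives $G\ll e^{-\delta(y+1/y)}$. So $\widehat f$ is entire. If it vanishes at the zeros, Proposition 3.3 gives $f=0$. This proves (i).

Baker, Harman and Pintz [1] proved that $p_{n+1}-p_n\ll p_n^{21/40}$. The gaps of $Y_\pm$ are therefore $\ll p^{2/d-19/40}$, and they tend to $0$ when $d>80/19$. In that case $Y_\pm$ contain separated sets of arbitrarily large lower density. This proves (ii). $\bullet$

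## 6. Conclusion

The evaluations at the zeros of an L-function, together with the evaluations at a discrete set of nodes, are complete above the density $dq^{-1/d}$ and incomplete below it. The proofs use $\xi$ only through its finite order, (1.1) and (1.2). They therefore give no information on the Riemann hypothesis, and they remain valid when finitely many zeros are added or removed symmetrically.

Two questions remain open.

- For $K^\infty$ we do not treat the critical density itself. Our interpolation formulas are redundant, whereas the formula of [3] is not.
- For the primes, the threshold $d=2$ is established in $\mathcal A$ only. In $K^\infty$ the degrees $2<d\le80/19$ are not covered. The proof of Theorem 4(ii) would cover them all if $p_{n+1}-p_n\ll_\varepsilon p_n^\varepsilon$.

## References

[1] Baker R. C., Harman G., Pintz J., *The difference between consecutive primes, II*, Proc. London Math. Soc. **83** (2001), 532–562.

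[2] Beurling A., *Collected Works, Vol. 2: Harmonic Analysis*, Birkhäuser, 1989.

[3] Bondarenko A., Radchenko D., Seip K., *Fourier interpolation with zeros of zeta and L-functions*, Constr. Approx. **57** (2023), 405–461.

[4] Burnol J.-F., *Sur certains espaces de Hilbert de fonctions entières, liés à la transformation de Fourier et aux fonctions L de Dirichlet et de Riemann*, arXiv:math/0105120.

[5] Burnol J.-F., *Two complete and minimal systems associated with the zeros of the Riemann zeta function*, J. Théor. Nombres Bordeaux **16** (2004), 65–94.

[6] Kahane J.-P., *Sur les fonctions moyenne-périodiques bornées*, Ann. Inst. Fourier **7** (1957), 293–314.

[7] Kulikov A., *Fourier interpolation and time-frequency localization*, J. Fourier Anal. Appl. **27** (2021).

[8] Kulikov A., Nazarov F., Sodin M., *Fourier uniqueness and non-uniqueness pairs*, J. Math. Phys. Anal. Geom. **21** (2025), 84–130.

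[9] Levin B. Ya., *Lectures on Entire Functions*, Amer. Math. Soc., 1996.

[10] Lysen T. K., *Discrete Pauli pairs*, arXiv:2605.23079.

[11] Olevskii A., Ulanovskii A., *Functions with Disconnected Spectrum*, Amer. Math. Soc., 2016.

[12] Radchenko D., Viazovska M., *Fourier interpolation on the real line*, Publ. Math. IHÉS **129** (2019), 51–81.

[13] Ramos J. P. G., Sousa M., *Fourier uniqueness pairs of powers of integers*, J. Eur. Math. Soc. **24** (2022).
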